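\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\hth}{\widehat\theta}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Monte Carlo calibration of arbitrary goodness--of--fit statistics under composite hypotheses, and its square--root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a rule for generating artificial samples under a composite parametric hypothesis such that the Monte Carlo test based on any statistic has asymptotically correct level. Its cost is comparable to that of the parametric bootstrap. For a fixed number $d$ of parameters it needs only a simulator and a root--$n$ consistent estimator, and it loses an arbitrarily small fraction of local efficiency. In regular families of growing dimension it is valid when $d^2=o(n)$ and fully efficient when $d^2\log n=o(n)$. The square--root threshold cannot be improved: in an explicit regular family, any rule that changes many more than $n^2/d^2$ observations makes some statistic reject a true hypothesis with probability close to one.
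\end{abstract}

\section{Introduction}
Let $\bX=(X_1,\ldots,X_n)$ consist of independent and identically distributed (i.i.d.) observations in $\R^p$, continuous or discrete. The hypothesis under test is that their law belongs to a family $\{P_\theta:\theta\in\Theta\}$, $\Theta\subset\R^d$. If the family has one member, every statistic can be calibrated by ranking it among its values on simulated samples (Dwass, 1957). Chen et al.\ (2022) aim at a comparably general method for composite hypotheses, using only a simulator and an estimator. Their theory covers a characteristic function statistic and elliptical families with known generator, where affine equivariance removes the parameter.

For other families the usual tool is the parametric bootstrap, which has to be justified statistic by statistic; see Stute et al.\ (1993) and Genest and R\'emillard (2008). Some restriction is unavoidable. For example, if $P_\theta={\cal N}(\theta,{\rm I}_d)$ and $\theta=0$, then $n|\overline X|^2$ is about $d$ for the data and about $2d$ for a bootstrap sample. For large $d$ the statistic $-|\overline X|$ therefore nearly always rejects, whatever the sample size.

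Methods that work for all statistics at once condition on a sufficient statistic (Engen and Lilleg{\aa}rd, 1997) or on an approximately sufficient one. The latter approach is due to Barber and Janson (2022) and was developed by Zhu and Barber (2023) and Bhaduri et al.\ (2025). It relies on the likelihood, and we know of no result showing that the resulting Markov chain samplers retain full power, or determining how many parameters such a method can tolerate. Barber and Ramdas (2026) list sharp accuracy bounds for simulation--based inference as an open problem.

We settle the general question in three steps.
\begin{enumerate}
\item[(i)] For fixed $d$, a simulator and a root--$n$ consistent estimator suffice, assuming only Hellinger differentiability with nonsingular information. A bootstrap sample has to be corrected at a vanishing fraction of its positions to become valid for every statistic. The local efficiency is arbitrarily close to one.
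\item[(ii)] In regular families of growing dimension the same method is valid for $d^2=o(n)$. It attains the local Neyman--Pearson bound for $d^2\log n=o(n)$.
\item[(iii)] When $d^2/n\to\infty$ there is a regular family in which no such method exists, whatever its computational cost.
\end{enumerate}

Section \ref{s2} contains the definitions. Section \ref{s3} constructs the artificial samples in an exponential family, and Section \ref{s4} passes to an arbitrary family. Statements (i)--(iii) are made precise in Section \ref{s5}. Section \ref{s6} lists the steps of the test and Section \ref{s7} concludes. The proofs are in the Appendix.

\section{Background}\label{s2}
A \emph{scheme} is a randomized rule, not depending on $\theta$ or on the statistic, that turns $\bX$ into $M$ artificial samples $\bX^{(1)},\ldots,\bX^{(M)}$ of size $n$, called \emph{copies}. The Monte Carlo $p$--value of a statistic $T$ is
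\[
p_T=\frac{1+\#\{l:T(\bX^{(l)})\ge T(\bX)\}}{M+1}.
\]
Let $\varepsilon(\theta)$ be the total variation distance between the law of $(\bX,\bX^{(1)},\ldots,\bX^{(M)})$ under $P_\theta$ and the set of exchangeable laws. Part (a) below is standard. Part (b) shows that a scheme valid for every statistic must nearly preserve posterior distributions.

\begin{prop}\label{p1}
(a) For every $T$ and $\alpha$, $\Prb_\theta(p_T\le\alpha)\le\alpha+\varepsilon(\theta)$.

(b) Let $(\theta,\bX)$ have a joint law with posterior densities $\pi(\cdot\,|\bx)$, where $\pi(\cdot\,|\bx)=0$ for impossible $\bx$. Put $T_\theta(\bx)=\pi(\theta|\bx)$. Then every copy $\bX'$ satisfies
\[
\Prb\{T_\theta(\bX')\ge T_\theta(\bX)\mid \bX,\bX'\}\le\int\sqrt{\pi(u|\bX)\,\pi(u|\bX')}\,{\rm d}u .
\]
\end{prop}

Indeed, (a) holds without the error term for exchangeable laws. For (b), $\theta$ has density $\pi(\cdot\,|\bX)$ given $(\bX,\bX')$, and on the event in question this density is at most the integrand.

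We write $Pg=\int g\,{\rm d}P$, and $H(P,Q)$ for the $L^2$ distance between the square roots of the densities. The total variation distance between $P^{\otimes m}$ and $Q^{\otimes m}$ is at most $\sqrt m\,H(P,Q)$. The letter $C$ denotes positive constants.

\begin{rem}
Several ingredients below are borrowed. Conditioning on a score perturbed by Gaussian noise, with Metropolis proposals from the fitted law, comes from Barber and Janson (2022). Their bound involves the squared estimation error times the operator norm of the centred Hessian. With the usual orders $d/n$ and $\sqrt{nd}$, it vanishes when $d^3=o(n)$. Starting all copies from a common hub is due to Besag and Clifford (1989), and local approximation by an exponential family to Le Cam (1960). Lemma \ref{lKV} is the variance bound of Kipnis and Varadhan (1986). Awan and Cai (2025) also adjust a bootstrap sample so that it reproduces an efficient estimate. To our knowledge Theorem \ref{t1}(c) and Theorems \ref{t3}--\ref{t5} are new.
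\end{rem}

\section{Preamble: Artificial samples for an exponential family}\label{s3}
Fix a law $P$ that can be simulated, a \emph{feature} map $s:\R^p\to\R^d$ with $|s|\le B$, and a number $\sigma>0$. For $h\in\R^d$ let $Q_h$ be the law with density proportional to $e^{h^\top s}$ with respect to $P$.

A state is a sample $(x_1,\ldots,x_m)$ together with a vector $r\in\R^d$. To \emph{update} position $i$, draw a proposal $Z\sim P$, put $\Delta=s(Z)-s(x_i)$, and with probability
\begin{equation}\label{acc}
a(r,\Delta)=\min\Big\{1,\ \exp\Big(\frac{2r^\top\Delta-|\Delta|^2}{2\sigma^2}\Big)\Big\}
\end{equation}
replace $(x_i,r)$ by $(Z,r-\Delta)$. The total $r+\sum_i s(x_i)$ does not change. A \emph{forward sweep} updates positions $1,\ldots,m$ in this order, and a \emph{backward sweep} uses the reverse order. From an initial state $(X_1,\ldots,X_m,R)$, one backward sweep leads to the \emph{hub}. The copies are the results of $M$ independent forward sweeps from the hub. The procedure does not involve $h$.

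For $g\in L^2(P)$, let $\beta(g)$ be the standard deviation of the least squares regression of $g$ on $s$ under $P$.

\begin{thm}\label{t1}
Let $X_1,\ldots,X_m$ be i.i.d.\ from $Q_h$, and let $R\sim{\cal N}(\sigma^2h,\sigma^2{\rm I}_d)$ be independent of them.

(a) The sample and its $M$ copies are exchangeable.

Suppose also that $\sigma\ge8B$ and $\sigma|h|\le1$. Let $(Y_1,\ldots,Y_m)$ be a copy and $Z_1,\ldots,Z_m$ the proposals of its forward sweep.

(b) The expected fraction of these proposals that are rejected is at most $6B/\sigma$.

(c) For every $g\in L^2(P)$, with an absolute constant $C$,
\[
\frac1m\E\Big[\sum_{i=1}^m\{g(Y_i)-Q_hg\}-\sum_{i=1}^m\{g(Z_i)-Pg\}\Big]^2
\le C\Big\{\beta(g)^2+\Big(\frac B\sigma+me^{-\sigma^2/(24B^2)}\Big)\Var_Pg\Big\}.
\]
\end{thm}

Part (c) is the source of the power results. It says that, in directions uncorrelated with the features, a single sweep forgets the data. This does not follow from (b), because the rejections are adaptive and may be far more numerous than $\sqrt m$. Note that the bound does not contain $d$ and assumes nothing about mixing.

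\section{Artificial samples for a general composite hypothesis}\label{s4}
Set aside the last $n_0$ observations as a \emph{pilot}, and put $m=n-n_0$. From the pilot compute an estimate $\hth\in\Theta$ and take $P=P_{\hth}$. The features $s$ may depend on the pilot and on auxiliary simulations. Draw $R\sim{\cal N}(0,\sigma^2{\rm I}_d)$ independently, apply the procedure of Section \ref{s3} to $(X_1,\ldots,X_m,R)$, and append the unchanged pilot to every copy. This is our scheme.

\begin{thm}\label{t2}
For an arbitrary family, let the data come from $P_\theta$, and let $h$ be any measurable function of the pilot and the auxiliary simulations. Put
\[
\bar\varepsilon=\E\min\big\{1,\ \sqrt m\,H(P_\theta,Q_h)+\sigma|h|\big\}.
\]
The joint law of all variables in the scheme is within total variation distance $\bar\varepsilon$ of a law under which, given the pilot and the auxiliary simulations, $(X_1,\ldots,X_m,R)$ is as in Theorem \ref{t1}. In particular $\varepsilon(\theta)\le\bar\varepsilon$.
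\end{thm}

The natural choice for $s$ is the score at $\hth$, with $h=\theta-\hth$. Then $|h|^2$ is of order $d/n_0$ and $B^2$ is of order $d$. Validity asks for $\sigma^2\ll n_0/d$, while Theorem \ref{t1}(b) asks for $\sigma^2\gg d$. The two demands are compatible exactly when $d^2\ll n_0$.

\section{Asymptotics}\label{s5}
Let $M$ be fixed and $n\to\infty$. We denote by $\dot\ell_\theta$ the score and consider three properties at a parameter value $\theta$.
\begin{enumerate}
\item[(V)] \emph{Validity.} $\varepsilon(\theta)\to0$.
\item[(F)] \emph{Freshness.} Outside $o_{\Prb}(n)$ positions, the first $m$ entries of each copy agree with a sample which, given the data, is i.i.d.\ from a member of the family.
\item[(E)] \emph{Efficiency.} Let $g=g_n$ be uniformly bounded functions with values in a fixed $\R^k$, such that $P_\theta g=0$, $P_\theta(g\dot\ell_\theta^\top)=0$ and $P_\theta(gg^\top)\to\Sigma$. Put $G(\bx)=m^{-1/2}\sum_{i\le m}g(x_i)$. Then the conditional law of $(G(\bX^{(1)}),\ldots,G(\bX^{(M)}))$ given $\bX$ converges weakly, in probability, to ${\cal N}(0,\Sigma)^{\otimes M}$. This holds under $P_\theta$ and under every contiguous sequence of alternatives.
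\end{enumerate}

To interpret (E), take $k=1$, $\Sigma=1$, $n_0/n\to\eta$, and the alternative with density $1+\lambda g/\sqrt n$ relative to $P_\theta$, $\lambda>0$. Then $G(\bX)$ is asymptotically ${\cal N}(\lambda\sqrt{1-\eta},1)$. Hence the test based on $G$ has the same limiting power as if its copies were drawn from the true $P_\theta$. As $M\to\infty$ this power tends to $\Phi(\lambda\sqrt{1-\eta}-z_\alpha)$, where $z_\alpha$ is the upper normal quantile. For $\eta=0$ this is the Neyman--Pearson bound with $\theta$ known. Orthogonality to the score is no restriction, since a departure along the score stays in the family to first order.

\subsection{A fixed number of parameters}
Here the features are obtained by simulation, and no density is ever evaluated. Let ${\cal A}_n$ be nested partitions of $\R^p$ into at most $n^{1/4}$ Borel cells, which together generate the Borel $\sigma$--field. Put $t=n^{-1/4}$ and let $e_1,\ldots,e_d$ be the coordinate vectors. Simulate $n$ observations from $P_{\hth}$ and $n$ from each $P_{\hth+te_j}$, with empirical measures $\widehat P$ and $\widehat P_j$. On a cell $A\in{\cal A}_n$ define
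\begin{equation}\label{feat}
s_j=\frac2t\Big(\sqrt{\widehat P_j(A)/\widehat P(A)}-1\Big),\quad\text{clipped to }[-n^{1/8},n^{1/8}].
\end{equation}
Set $s_j=0$ on $A$ if $\widehat P(A)=0$, and everywhere if $\hth+te_j\notin\Theta$.

\begin{thm}\label{t3}
Let $d$ be fixed and $\Theta$ open. Suppose that $P_\theta$ has density $p_\theta$ with respect to a measure $\nu$, that $\theta\mapsto\sqrt{p_\theta}\in L^2(\nu)$ is continuously differentiable with nonsingular Fisher information, and that $\hth-\theta=O_{\Prb}(n_0^{-1/2})$. Fix $\eta\in(0,1)$ and use the features \eqref{feat} with $n_0=\lceil\eta n\rceil$ and $\sigma=n^{1/4}$. Then {\rm(V)}, {\rm(F)} and {\rm(E)} hold at every $\theta$.
\end{thm}

This covers, for instance, the multivariate Student--t family with unknown degrees of freedom, as well as skewed and discrete families and families with intractable densities.

\begin{rem}
The conclusion extends to statistics of the form $T=\|G\|^2+o_{\Prb}(1)$, where $g$ is a fixed square integrable function with values in a Hilbert space, centred and orthogonal to the score. Weighted $L^2$ distances between characteristic functions typically have this form when an efficient estimator is used. To see the extension, approximate $g$ in $L^2(P_\theta)$ by bounded finite--dimensional functions with the same orthogonality. The error is small for the data. It is also small for the copies, since each is within $o(1)$ of a null sample in total variation.
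\end{rem}

\subsection{A growing number of parameters}
Now the family, $d$ and $\theta$ may depend on $n$. We call the family \emph{regular with constant $K$} if $\Theta$ is convex, $\ell_\theta=\log p_\theta$ is twice continuously differentiable in $\theta$, and for all $\theta$, $x$ and unit vectors $u,v$:
\begin{enumerate}
\item[(R1)] $|\dot\ell_\theta(x)|^2\le Kd$ and $K^{-1}\le P_\theta(u^\top\dot\ell_\theta)^2\le K$;
\item[(R2)] $P_\theta(u^\top\ddot\ell_\theta v)^2\le K$;
\item[(R3)] for each $n_0$ there is an estimator with $\E_\theta|\hth-\theta|^2\le Kd/n_0$.
\end{enumerate}

\begin{thm}\label{t4}
Let the family be regular with a fixed constant $K$, and use $s=\dot\ell_{\hth}$. If $\sigma^2\ge Kd$, then
\begin{equation}\label{rate}
\sup_\theta\varepsilon(\theta)\le C_K\Big(\frac{d\sqrt n}{n_0}+\sigma\sqrt{\frac d{n_0}}\Big).
\end{equation}

(a) If $\zeta=d^2/n\to0$, then the choice $n_0=\lceil n\zeta^{1/5}\rceil$, $\sigma^2=\sqrt{n_0}$ gives {\rm(V)} and {\rm(F)}, uniformly in $\theta$.

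(b) If $\zeta=d^2\log n/n\to0$, then the choice $n_0=\lceil n\zeta^{1/5}\rceil$, $\sigma^2=\sqrt{n_0\log n}$ gives {\rm(V)}, {\rm(F)} and {\rm(E)} along every sequence of parameters.

In both cases $n_0/n\to0$.
\end{thm}

\subsection{The square--root barrier}
Let $d\ge3$. An observation is either the symbol $0$ or an unordered pair $\{j,k\}$ of distinct elements of $\{1,\ldots,d\}$. Let $\mu$ give mass $1/2$ to $0$ and spread the rest uniformly over the pairs. For $\theta\in\Theta=[-\frac1{10},\frac1{10}]^d$ define
\begin{equation}\label{fam}
\frac{{\rm d}P_\theta}{{\rm d}\mu}\propto e^{f_\theta},\qquad f_\theta(0)=0,\qquad f_\theta(\{j,k\})=\theta_j+\theta_k+\theta_j\theta_k .
\end{equation}
Without the product term this would be an exponential family, and conditioning on its sufficient statistic would give exchangeable copies for every $d$.

Let $N_{jk}(\bx)$ count the occurrences of $\{j,k\}$ in a sample $\bx$, and put
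\[
\Lambda(\bx,\bx')=\sum_{j<k}\{N_{jk}(\bx)-N_{jk}(\bx')\}^2 .
\]
After reordering, $\bx$ and $\bx'$ differ in at most $\Lambda(\bx,\bx')$ entries.

\begin{thm}\label{t5}
In the parameter $\theta/\sqrt d$, the family \eqref{fam} is regular with an absolute constant. If $n\ge13d\log(4d)$, then for every scheme and every $L>0$ there are $\theta\in\Theta$ and a statistic $T$ such that
\begin{equation}\label{low}
\Prb_\theta\Big(p_T=\frac1{M+1}\Big)\ge\Prb_\theta\Big(\min_l\Lambda(\bX,\bX^{(l)})\ge L\Big)-2Me^{-cLd^2/n^2}-de^{-n/(10d)},
\end{equation}
where $c=1/22000$.

In particular, let $d^2/n\to\infty$ and $n/(d\log d)\to\infty$. If a scheme satisfies {\rm(F)} uniformly in $\theta$, with $m/n$ bounded away from zero, then for some sequence of statistics and parameters the null rejection probability tends to one at every level $\alpha\ge1/(M+1)$.
\end{thm}

Thus a scheme cannot both change many more than $n^2/d^2$ observations and be valid for every statistic. For $d^2\gg n$ its copies must essentially repeat the data. Together with Theorem \ref{t4}(a), this identifies $d\asymp\sqrt n$ as the threshold for regular families. The obstruction is statistical curvature in the sense of Efron (1975): the copies must reproduce the observed information, which has about $d^2$ free entries.

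\section{Computational procedure}\label{s6}
For a statistic $T$ and a level $\alpha$ the test runs as follows.
\begin{enumerate}
\item[Step 1.] (Pilot) Compute $\hth$ from the last $n_0$ observations. Take as features either \eqref{feat} or the score at $\hth$. Only differences of features enter \eqref{acc}, so an unnormalized log--density suffices.
\item[Step 2.] (Hub) Draw $R\sim{\cal N}(0,\sigma^2{\rm I}_d)$ and apply a backward sweep to $(X_1,\ldots,X_m,R)$, with proposals from $P_{\hth}$.
\item[Step 3.] (Copies) Run $M$ independent forward sweeps from the hub, and append the pilot to each result.
\item[Step 4.] (Decision) Reject if $p_T\le\alpha$.
\end{enumerate}
Steps 2 and 3 use $(M+1)m$ simulated observations and $O(Mmd)$ arithmetic operations, apart from evaluating $s$. The parametric bootstrap uses $Mn$ simulated observations.

\section{Conclusion}\label{s7}
A composite hypothesis can be calibrated by simulation as generally as a simple one, with essentially no loss of local power, as long as the number of parameters stays below the square root of the sample size. Beyond that order this is impossible in general.

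The barrier concerns rules that serve all statistics at once. It does not exclude procedures adapted to one statistic, such as the maximized Monte Carlo test of Dufour (2006), or the use of invariance. Three matters are left open. We do not know whether the logarithm in Theorem \ref{t4}(b) is needed. Our power results concern contiguous alternatives only. Finally, the tuning constants were chosen for the proofs, and we report no numerical study.

\section{Appendix}

\subsection{Preliminary results}

The first lemma writes a directional derivative as a weighted finite difference, up to an exponentially small error.

\begin{lem}\label{lH}
Let $R\sim{\cal N}(\mu_0,\sigma^2{\rm I}_d)$, $0<\delta\le1/4$ and $J=\lfloor1/(8\delta^2)\rfloor$. There are measurable functions $w(r,\Delta)$ and $\rho(r,\Delta)$ such that, for $|\Delta|\le\delta\sigma$ and bounded $\varphi$,
\[
\E\big[w(R,\Delta)\{\varphi(R-\Delta)-\varphi(R)\}\big]=\E\big[\varphi(R)\{-\Delta^\top(R-\mu_0)/\sigma^2+\rho(R,\Delta)\}\big],
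\]
with $\|w(R,\Delta)-1\|_4\le C\delta$ and $\|\rho(R,\Delta)\|_2\le2^{-J}$.
\end{lem}

\begin{proof}
We may assume $\Delta\ne0$. Let $\omega$ be the density of $R$, $\partial=\Delta^\top\nabla$, $\tau=|\Delta|/\sigma\le\delta$ and $\xi=\Delta^\top(R-\mu_0)/(\sigma|\Delta|)\sim{\cal N}(0,1)$. Then $(\partial^k\omega/\omega)(R)=(-\tau)^k{\rm He}_k(\xi)$. The Hermite polynomials ${\rm He}_k$ are orthogonal with $\|{\rm He}_k\|_2^2=k!$, and $\|{\rm He}_k\|_4\le3^{k/2}\sqrt{k!}$ by hypercontractivity (Janson, 1997, Chapter 5).

Write $z/(e^z-1)=\sum_k\kappa_kz^k$. Here $\kappa_0=1$ and $|\kappa_k|\le2^{-k}$. Put $q(z)=\sum_{k\le J}\kappa_kz^k$ and $w=q(\partial)\omega/\omega$. Since $\delta\sqrt{3k}/2\le1/3$ for $k\le J$,
\[
\|w-1\|_4\le\sum_{k=1}^J\big(\delta\sqrt{3k}/2\big)^k\le\delta\sum_{k\ge1}\sqrt k\,3^{1-k}\le C\delta .
\]
Next,
\[
(e^z-1)q(z)=z+\sum_{k\ge J+2}c_kz^k,\qquad |c_k|=\Big|\sum_{i\le J}\frac{\kappa_i}{(k-i)!}\Big|\le\frac2{(k-J)!}.
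\]
By a change of variables, the left side of the asserted identity is $\int\varphi(r)\{(w\omega)(r+\Delta)-(w\omega)(r)\}\,{\rm d}r$. Since $w\omega$ is entire, the bracket equals $(e^\partial-1)q(\partial)\omega$. This gives the identity with $\rho=\sum_{k\ge J+2}c_k(-\tau)^k{\rm He}_k(\xi)$. Using $(J+l)!\le2^{J+l}J!\,l!$, we obtain
\[
\|\rho\|_2^2\le4\sum_{l\ge2}\frac{(J+l)!}{(l!)^2}\delta^{2(J+l)}\le4(2J\delta^2)^J\sum_{l\ge2}\frac{(2\delta^2)^l}{l!}\le4^{-J}.\qedhere
\]
\end{proof}

\begin{lem}\label{lKV}
Let $(R_i)$ be a stationary reversible Markov chain with transition operator $\mathsf K$, and let ${\cal E}(\varphi)=\langle\varphi,(I-\mathsf K)\varphi\rangle$. Suppose that $b\in L^2$ satisfies $|\langle b,\varphi\rangle|\le\epsilon_1{\cal E}(\varphi)^{1/2}+\epsilon_2\|\varphi\|$ for all bounded $\varphi$. Then
\[
\E\Big(\sum_{i=0}^{m-1}b(R_i)\Big)^2\le4m(\epsilon_1^2+m\epsilon_2^2).
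\]
\end{lem}

\begin{proof}
The assumption extends to all $\varphi\in L^2$. Take $\lambda=2/m$ and $\varphi=(\lambda+I-\mathsf K)^{-1}b$. Then $V=\langle b,\varphi\rangle=\lambda\|\varphi\|^2+{\cal E}(\varphi)$, so the Cauchy--Schwarz inequality gives $V\le\epsilon_1^2+\epsilon_2^2/\lambda$. For $x\in[-1,1]$,
\[
\sum_{0\le i,j<m}x^{|i-j|}\le\min\Big\{m^2,\frac{2m}{1-x}\Big\}\le\frac{4m}{1-x+\lambda};
\]
for $x<0$ the sum is at most $m$, by alternation. Integration against the spectral measure of $b$ bounds the second moment by $4mV$.
\end{proof}

\begin{lem}\label{lS}
Under the assumptions of Theorem \ref{t3}, let $\psi_\theta=\sqrt{p_\theta}$ and let $\dot\psi_{j}$ be its $j$th partial derivative at the true $\theta$. The features \eqref{feat} satisfy $\|s_j\psi_{\hth}-2\dot\psi_j\|\to0$ in probability, in the norm of $L^2(\nu)$.
\end{lem}

\begin{proof}
Write $P_j=P_{\hth+te_j}$, and let $H_n$ be the distance $H$ between restrictions to ${\cal A}_n$. Bounding $H_n^2$ by Pearson's statistic shows that $H_n(\widehat P,P)$ and $H_n(\widehat P_j,P_j)$ are $O_{\Prb}(n^{-3/8})$. Put $y_A=2\{\widehat P_j(A)^{1/2}-\widehat P(A)^{1/2}\}/t$. Since $H_n\le H$,
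\[
\Big(\sum_Ay_A^2\Big)^{1/2}\le\frac2tH(P_j,P)+o_{\Prb}(1)=2\|\dot\psi_j\|+o_{\Prb}(1).
\]
On each cell $s_j^2\widehat P(A)\le y_A^2$. Therefore
\begin{equation}\label{norm}
\|s_j\psi_{\hth}\|\le\Big(\sum_Ay_A^2\Big)^{1/2}+n^{1/8}H_n(\widehat P,P)\le2\|\dot\psi_j\|+o_{\Prb}(1).
\end{equation}

Let $\varphi$ be constant on the cells of a fixed partition from the sequence. Then $P(\varphi s_j)=\widehat P(\varphi s_j)+o_{\Prb}(1)$. On each cell, $s_j\widehat P(A)$ differs from $y_A\widehat P(A)^{1/2}$ by at most $n^{-1/8}y_A^2$, because clipping occurs only if $|y_A|>n^{1/8}\widehat P(A)^{1/2}$. Moreover
\[
y_A\widehat P(A)^{1/2}=\{\widehat P_j(A)-\widehat P(A)\}/t-ty_A^2/4 .
\]
Summing over the cells gives
\[
P(\varphi s_j)=(P_j\varphi-P\varphi)/t+o_{\Prb}(1)=2\langle\dot\psi_j,\varphi\psi_\theta\rangle+o_{\Prb}(1).
\]
Since $\psi_{\hth}\to\psi_\theta$ and \eqref{norm} holds, $\langle s_j\psi_{\hth},\varphi\psi_\theta\rangle\to2\langle\dot\psi_j,\varphi\psi_\theta\rangle$. The functions $\varphi\psi_\theta$ are dense among those vanishing on $\{\psi_\theta=0\}$. The derivative $\dot\psi_j$ vanishes there, because root densities are non--negative and $\theta$ is interior. Hence $\langle s_j\psi_{\hth},\dot\psi_j\rangle\to2\|\dot\psi_j\|^2$, which with \eqref{norm} proves the claim.
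\end{proof}

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{t1}]
Write $Q=Q_h$. Let $\omega$ and $\omega_0$ be the densities of ${\cal N}(\sigma^2h,\sigma^2{\rm I}_d)$ and ${\cal N}(0,\sigma^2{\rm I}_d)$.

(a) With $\Delta=s(z)-s(x)$, the measure of accepted moves is
\begin{equation}\label{flux}
a(r,\Delta)\,\omega(r)\,{\rm d}r\,Q({\rm d}x)P({\rm d}z)\ \propto\ e^{h^\top(r+s(x))}\min\{\omega_0(r),\omega_0(r-\Delta)\}\,{\rm d}r\,P({\rm d}x)P({\rm d}z).
\end{equation}
It is invariant under $(r,x,z)\mapsto(r-\Delta,z,x)$. So every update is reversible for $Q^{\otimes m}\otimes\omega$, and the backward sweep is the time reversal of the forward sweep. The hub therefore has law $Q^{\otimes m}\otimes\omega$. Given the hub, the initial state and the $M$ final states are i.i.d.

(b) Put $\delta=2B/\sigma\le1/4$. Then $|\Delta|\le\delta\sigma$, $|h^\top\Delta|\le\delta$ and $e^{-\delta}\le{\rm d}Q/{\rm d}P\le e^\delta$. For fixed $\Delta$ and $R\sim\omega$, the exponent in \eqref{acc} equals $\tau\xi-\tau^2/2+h^\top\Delta$, with $\tau\le\delta$ and $\xi$ standard normal. Consequently
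\begin{equation}\label{abound}
1-a\le\delta(|\xi|+2),\qquad 1/a\le e^{\delta(|\xi|+2)}.
\end{equation}
By stationarity each proposal is rejected with probability at most $3\delta$.

(c) In what follows $(R,X,Z)\sim\omega\otimes Q\otimes P$ and $\Delta=s(Z)-s(X)$. Let $u_0^\top\Delta$ be the orthogonal projection of $g(Z)-g(X)$ on the span of the coordinates of $\Delta$. Put $f=g-u_0^\top s$ and $\gamma=f(Z)-f(X)$. Then
\begin{equation}\label{orth}
\E(\gamma\Delta)=0,\qquad \|\gamma\|_2^2\le C\Var_Pg .
\end{equation}

\emph{The linear part.} The law $Q\otimes P$ has density $1+O(\delta)$ relative to $P\otimes P$. Under $P\otimes P$ the mean of $\{g(Z)-g(X)\}u^\top\Delta$ is $2\Cov_P(g,u^\top s)$. Hence
\[
\|u_0^\top\Delta\|_2=\sup_u\frac{\E[\{g(Z)-g(X)\}u^\top\Delta]}{\|u^\top\Delta\|_2}\le C\{\beta(g)+\delta(\Var_Pg)^{1/2}\}.
\]
The $Y_i$ are i.i.d.\ from $Q$, the $Z_i$ are i.i.d.\ from $P$, and $\Var_Q(u_0^\top s)+\Var_P(u_0^\top s)\le\|u_0^\top\Delta\|_2^2$. So the contribution of $u_0^\top s$ obeys the asserted bound. It remains to treat $f$.

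\emph{Martingale and drift.} Let $R_0,\ldots,R_m$ be the successive values of $r$ in the forward sweep. The hub's $i$th entry and $Z_i$ are independent of $R_0$ and of the variables used in earlier updates. By \eqref{flux}, $(R_i)$ is thus a stationary reversible Markov chain. With $D\varphi=\varphi(R-\Delta)-\varphi(R)$, its Dirichlet form is ${\cal E}(\varphi)=\frac12\E[a(D\varphi)^2]$.

Define $b(r)=\E[\gamma\,a(r,\Delta)]$. Given the earlier updates, $f(Y_i)$ has mean $Qf+b(R_{i-1})$. Therefore
\[
\{f(Y_i)-Qf\}-\{f(Z_i)-Pf\}=b(R_{i-1})+U_i,
\]
where the $U_i$ are martingale differences. Since $Y_i=Z_i$ on acceptance, \eqref{abound} gives
\[
\E U_i^2\le\E\{f(Y_i)-f(Z_i)\}^2=\E[\gamma^2(1-a)]\le3\delta\|\gamma\|_2^2 .
\]

\emph{The drift is negligible.} The symmetry of \eqref{flux} changes the sign of $\gamma$. So for bounded $\varphi$, with $w$ and $\rho$ from Lemma \ref{lH},
\[
-2\langle b,\varphi\rangle=\E[\gamma aD\varphi]=\E[\gamma(a-w)D\varphi]+\E[\gamma wD\varphi].
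\]
For each fixed $\Delta$, Lemma \ref{lH} and \eqref{abound} give $\E[(a-w)^2/a]\le\|a-w\|_4^2\|1/a\|_2\le C\delta^2$. By the Cauchy--Schwarz inequality the first term is at most $C\delta\|\gamma\|_2{\cal E}(\varphi)^{1/2}$ in absolute value. By Lemma \ref{lH} the second term equals
\[
-\sigma^{-2}\E(\gamma\Delta)^\top\E[(R-\sigma^2h)\varphi(R)]+\E[\gamma\,\varphi(R)\rho(R,\Delta)].
\]
The first summand vanishes by \eqref{orth}, and the second is at most $2^{-J}\|\gamma\|_2\|\varphi\|$ in absolute value. Lemma \ref{lKV} now yields
\[
\frac1m\E\Big(\sum_{i<m}b(R_i)\Big)^2\le C(\delta^2+m4^{-J})\|\gamma\|_2^2 .
\]
Finally $4^{-J}\le4e^{-\sigma^2/(24B^2)}$. Adding the three contributions proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Condition on the pilot and the auxiliary simulations. The law of $(X_1,\ldots,X_m,R)$ is $P_\theta^{\otimes m}\otimes\omega_0$. Its total variation distance to $Q_h^{\otimes m}\otimes\omega$ is at most $\sqrt mH(P_\theta,Q_h)+\sigma|h|$. All remaining variables are produced by the same Markov kernel under both laws. Take expectations and apply Theorem \ref{t1}(a).
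\end{proof}

\begin{proof}[Proof of Theorems \ref{t3} and \ref{t4}]
Take $h=\theta-\hth$. We first show that the conditions
\begin{equation}\label{c1}
\sqrt m\,H(P_\theta,Q_h)\to0,\qquad\sigma|h|\to0,\qquad B/\sigma\to0,
\end{equation}
in probability, imply (V) and (F), and that together with
\begin{equation}\label{c2}
\sigma^2/(B^2\log n)\to\infty,\qquad H(P,P_\theta)\to0,\qquad\beta(g)\to0
\end{equation}
for each coordinate of $g$, they imply (E).

The first assertion follows from Theorem \ref{t2} and Theorem \ref{t1}(b). For the second, boundedness of $g$ and \eqref{c1} give $\sqrt m\,Q_hg\to0$. Theorem \ref{t2} and Theorem \ref{t1}(c) then show that
\[
G(\bX^{(l)})=m^{-1/2}\sum_{i\le m}\{g(Z_i^{(l)})-Pg\}+o_{\Prb}(1),
\]
where $Z_i^{(l)}$ are the proposals of the $l$th forward sweep. Also $\Cov_Pg\to\Sigma$ in probability. Both statements persist under contiguous alternatives. Whatever the law of the data, the $Z_i^{(l)}$ are conditionally i.i.d.\ from $P$. The central limit theorem for bounded summands gives (E).

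To verify \eqref{c1} we use the fact that normalizing a vector at most doubles its distance to a given unit vector. Thus
\begin{equation}\label{nrm}
H(P_\theta,Q_h)\le2\big\|\sqrt{p_\theta}-\sqrt{p_{\hth}}\,e^{h^\top s/2}\big\|.
\end{equation}

\emph{Theorem \ref{t3}.} Here $B=\sqrt d\,n^{1/8}$, $\sigma=n^{1/4}$ and $|h|=O_{\Prb}(n^{-1/2})$. Since $B|h|\to0$, Lemma \ref{lS} and continuous differentiability give, in $L^2(\nu)$,
\[
\psi_{\hth}e^{h^\top s/2}=\psi_{\hth}+\sum_jh_j\dot\psi_j+o_{\Prb}(|h|)=\psi_\theta+o_{\Prb}(|h|).
\]
With \eqref{nrm} this proves \eqref{c1}. Lemma \ref{lS} also shows that $\Cov_Ps$ tends to the Fisher information, which is nonsingular, and that $\Cov_P(g,s)=P_\theta(g\dot\ell_\theta^\top)+o_{\Prb}(1)=o_{\Prb}(1)$. Hence $\beta(g)\to0$. The other parts of \eqref{c2} are immediate.

\emph{Theorem \ref{t4}.} Here $B=\sqrt{Kd}\le\sigma$. On the event $\sigma|h|\le1$ we have $B|h|\le1$. By (R1), any two densities on the segment from $\hth$ to $\theta$ then have ratio $1+O(B|h|)$, and at most $e$. The remainder $\ell_\theta-\ell_{\hth}-h^\top s$ is bounded by $2$. By Taylor's formula and (R2), its norm in $L^2(P_\theta)$ is at most $C_K|h|^2$. So \eqref{nrm} gives $H(P_\theta,Q_h)\le C_K|h|^2$, and
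\[
\bar\varepsilon\le\Prb(\sigma|h|>1)+C_K\sqrt m\,\E|h|^2+\sigma\E|h| .
\]
With (R3) this proves \eqref{rate}. Both stated choices satisfy $d\sqrt n/n_0\to0$, $\sigma^2d/n_0\to0$ and $\sigma^2/d\to\infty$, so \eqref{c1} holds uniformly in $\theta$.

In case (b) we also have $\sigma^2/(d\log n)\to\infty$, and $H(P,P_\theta)=O(B|h|)\to0$. For a unit vector $u$, orthogonality of $g$ to $\dot\ell_\theta$ gives
\[
\Cov_P(g,u^\top s)=P\{g\,u^\top(\dot\ell_{\hth}-\dot\ell_\theta)\}+(P-P_\theta)(g\,u^\top\dot\ell_\theta).
\]
The first term is $O(|h|)$ by (R2) and the second is $O(B|h|)$ by (R1), uniformly in $u$. Since $\Var_P(u^\top s)\ge1/K$, it follows that $\beta(g)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
On $\Theta$ we have $|f_\theta|\le0.21$, ${\rm d}P_\theta/{\rm d}\mu\le1.4$ and $0.44\le P_\theta(0)\le0.56$.

\emph{Regularity.} At $\{j,k\}$ we have $u^\top\nabla f_\theta=(u_j+u_k)+(\theta_ku_j+\theta_ju_k)$. For a uniform random pair, the first bracket has $L^2$ norm between $|u|/\sqrt d$ and $2|u|/\sqrt d$, and the second has norm at most $0.2|u|/\sqrt d$. Since $\nabla f_\theta(0)=0$, the variance of $u^\top\nabla f_\theta$ under $P_\theta$ is of exact order $|u|^2/d$. The score $\nabla f_\theta-P_\theta\nabla f_\theta$ is bounded in norm by an absolute constant. Furthermore $u^\top\ddot\ell_\theta v$ is the centred version of $u^\top\nabla^2f_\theta v$, minus $\Cov(u^\top\nabla f_\theta,v^\top\nabla f_\theta)$, and $u^\top\nabla^2f_\theta v=u_jv_k+u_kv_j$ at $\{j,k\}$. So its $L^2$ norm is at most $C|u||v|/d$. After rescaling, these facts are (R1) and (R2).

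For (R3) let
\[
F_j(\theta)=\frac{d\,P_\theta(j\in X)}{2P_\theta(0)}=\frac1{d-1}\sum_{k\ne j}e^{f_\theta(\{j,k\})}.
\]
With expectation over a uniform pair, the Jacobian $F'$ satisfies
\[
u^\top F'(\theta)u=\frac d2\E\big[e^{f_\theta}(u_j+u_k)\,u^\top\nabla f_\theta\big]\ge\frac12\big(e^{-0.21}-0.2e^{0.21}\big)|u|^2\ge\frac{|u|^2}4 .
\]
Hence $|F(\theta)-F(\theta')|\ge|\theta-\theta'|/4$. Estimate $F$ by inserting relative frequencies, with that of $0$ raised to $1/4$ if it is smaller. Then $\E|\widehat F-F(\theta)|^2\le Cd^2/n_0$. A minimizer $\hth$ of $|\widehat F-F(\cdot)|$ over $\Theta$ satisfies $|\hth-\theta|\le8|\widehat F-F(\theta)|$, which is (R3) after rescaling.

\emph{A prior with Gaussian posteriors.} Let $N(\bx)$ be the symmetric matrix of counts, with zero diagonal, and let $v(\bx)$ be its vector of row sums. Then $\sum_if_\theta(x_i)=\theta^\top v+\frac12\theta^\top N\theta$. Put ${\cal G}=\{\bx:\max_jv_j\le2n/d\}$. For $\theta\in\Theta$ each $v_j$ is binomial with mean at most $1.4n/d$, so Chernoff's bound gives
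\begin{equation}\label{G}
P_\theta^{\otimes n}({\cal G}^c)\le de^{-n/(10d)} .
\end{equation}
Let $\Gamma(\bx)=(50n/d){\rm I}_d-N(\bx)$. On ${\cal G}$, both the spectral norm and the $\ell^\infty$ operator norm of $N$ are at most $2n/d$. So the eigenvalues of $\Gamma$ lie in $[48n/d,52n/d]$, and $|\Gamma^{-1}v|_\infty\le1/24$. Define a probability law $\Pi$ for $\theta\in\R^d$ and $\bx$ by
\[
\Pi({\rm d}\theta,{\rm d}\bx)\propto{\bf1}_{\cal G}(\bx)\exp\{\theta^\top v(\bx)-\tfrac12\theta^\top\Gamma(\bx)\theta\}\,{\rm d}\theta\,\mu^{\otimes n}({\rm d}\bx).
\]
Given $\theta$, the sample has law $P_\theta^{\otimes n}(\cdot\,|{\cal G})$. Given $\bx$, the parameter is ${\cal N}(\Gamma^{-1}v,\Gamma^{-1})$. The Gaussian tail bound shows that $\Pi(\theta\notin\Theta)\le2de^{-n/(13d)}\le1/2$.

\emph{Distinct samples have distinct posteriors.} For $\bx,\bx'\in{\cal G}$ with matrices $\Gamma,\Gamma'$, put $A=(\Gamma+\Gamma')/2$ and $S=A^{-1/2}(\Gamma-\Gamma')A^{-1/2}/2$. The formula for the affinity of two Gaussian laws gives
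\[
\int\sqrt{\pi(u|\bx)\pi(u|\bx')}\,{\rm d}u\le\frac{(\det\Gamma\det\Gamma')^{1/4}}{(\det A)^{1/2}}=\det({\rm I}_d-S^2)^{1/4}\le e^{-\|S\|_F^2/4},
\]
where $\|\cdot\|_F$ is the Frobenius norm. Since $\|\Gamma-\Gamma'\|_F^2=2\Lambda(\bx,\bx')$ and $\|A\|\le52n/d$, this is at most $e^{-c\Lambda(\bx,\bx')d^2/n^2}$. If $\bx'\notin{\cal G}$, the integral is zero.

\emph{The statistic.} Let $T_\theta$ be as in Proposition \ref{p1}(b). Let ${\cal B}$ be the event that some copy has both $\Lambda(\bX,\bX^{(l)})\ge L$ and $T_\theta(\bX^{(l)})\ge T_\theta(\bX)$. That proposition gives $\Pi({\cal B})\le Me^{-cLd^2/n^2}$. As $\Pi(\theta\in\Theta)\ge1/2$, some $\theta\in\Theta$ satisfies $\Prb_\theta({\cal B}\,|\bX\in{\cal G})\le2Me^{-cLd^2/n^2}$. Take $T=T_\theta$ for this $\theta$. Outside ${\cal B}$, if all copies have $\Lambda\ge L$, then $p_T=1/(M+1)$. Together with \eqref{G} this proves \eqref{low}.

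\emph{The last assertion.} Under any member of the family, each pair has probability at most $3/d^2$. The pairs present in the data therefore have total probability at most $3n/d^2\to0$, whereas all pairs together have probability at least $0.44$. By (F), with probability tending to one uniformly in $\theta$, each copy has at least $m/3$ entries that are pairs absent from the data. Then $\Lambda\ge m/3$, and \eqref{low} with $L=m/3$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{} Awan, J., Cai, Z., 2025. One step to efficient synthetic data. Statist. Sinica 35.
\bibitem{} Barber, R.F., Janson, L., 2022. Testing goodness-of-fit and conditional independence with approximate co-sufficient sampling. Ann. Statist. 50, 2514--2544.
\bibitem{} Barber, R.F., Ramdas, A., 2026. Monte Carlo testing: non-asymptotic guarantees without joint exchangeability. arXiv:2607.23010.
\bibitem{} Besag, J., Clifford, P., 1989. Generalized Monte Carlo significance tests. Biometrika 76, 633--642.
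\bibitem{} Bhaduri, R., Bhattacharyya, A., Barber, R.F., Janson, L., 2025. Conditioning on posterior samples for flexible frequentist goodness-of-fit testing. Preprint.
\bibitem{} Chen, F., Jim\'enez-Gamero, M.D., Meintanis, S., Zhu, L., 2022. A general Monte Carlo method for multivariate goodness-of-fit testing applied to elliptical families. arXiv:2206.09188.
\bibitem{} Dufour, J.-M., 2006. Monte Carlo tests with nuisance parameters: a general approach to finite-sample inference and nonstandard asymptotics. J. Econometrics 133, 443--477.
\bibitem{} Dwass, M., 1957. Modified randomization tests for nonparametric hypotheses. Ann. Math. Statist. 28, 181--187.
\bibitem{} Efron, B., 1975. Defining the curvature of a statistical problem (with applications to second order efficiency). Ann. Statist. 3, 1189--1242.
\bibitem{} Engen, S., Lilleg{\aa}rd, M., 1997. Stochastic simulations conditioned on sufficient statistics. Biometrika 84, 235--240.
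\bibitem{} Genest, C., R\'emillard, B., 2008. Validity of the parametric bootstrap for goodness-of-fit testing in semiparametric models. Ann. Inst. H. Poincar\'e Probab. Statist. 44, 1096--1127.
\bibitem{} Janson, S., 1997. Gaussian Hilbert Spaces. Cambridge University Press, Cambridge.
\bibitem{} Kipnis, C., Varadhan, S.R.S., 1986. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. Comm. Math. Phys. 104, 1--19.
\bibitem{} Le Cam, L., 1960. Locally asymptotically normal families of distributions. Univ. California Publ. Statist. 3, 37--98.
\bibitem{} Stute, W., Gonz\'alez Manteiga, W., Presedo Quindimil, M., 1993. Bootstrap based goodness-of-fit tests. Metrika 40, 243--256.
\bibitem{} Zhu, W., Barber, R.F., 2023. Approximate co-sufficient sampling with regularization. Preprint.
\end{thebibliography}

\end{document}
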